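\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\stab}{\mathrm{STAB}}
\newcommand{\qstab}{\mathrm{QSTAB}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Smaller extended formulations for perfect graphs\\ in output-efficient time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yannakakis' protocol yields an extended formulation of size $n^{O(\log n)}$ for the stable set polytope of a perfect graph on $n$ vertices, and Aprile and Faenza showed that a formulation of this size can be written down in time $n^{O(\log n)}$. We reduce both the size and the time to $n^{O(\sqrt{\log n})}$. The formulation comes from a new deterministic protocol, of complexity $O(\log^{3/2}n)$, for the clique versus stable set problem in perfect graphs. We also show that forbidding any fixed induced subgraph is enough to obtain, in output-efficient time, a relaxation of size $n^{o(\log n)}$ that implies all clique inequalities. This is known to be impossible for unrestricted graphs. Whether perfect graphs admit formulations of polynomial size remains open.
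\end{abstract}

\section{Introduction}\label{sec:intro}

A polytope with exponentially many facets may be the projection of a polyhedron with few. A linear description of such a polyhedron is an \emph{extended formulation}, and its \emph{size} is its number of inequalities. For optimization, two quantities matter: how small an extended formulation can be, and how long it takes to write it down.

Stable set polytopes of perfect graphs are one of the oldest test cases for both. Yannakakis~\cite{Y} gave a deterministic protocol that decides, with $O(\log^2 n)$ bits, whether a clique and a stable set of an $n$-vertex graph intersect. For every graph, this implies a formulation of size $n^{O(\log n)}$ lying between the stable set polytope and its clique relaxation, and for perfect graphs the formulation is exact. He asked whether polynomial size can be achieved for perfect graphs. Aprile and Faenza~\cite{AF} later gave a general method to turn deterministic protocols into formulations in output-efficient time. Their main application is a construction of size $n^{O(\log n)}$, for every graph, that runs in time $n^{O(\log n)}$.

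\smallskip

For unrestricted graphs, this bound is now known to be optimal. Following G\"o\"os~\cite{G} and Balodis et al.~\cite{BBGJK}, Pabbaraju~\cite{P} found graphs for which $n^{\Omega(\log n)}$ rectangles are needed to cover the disjoint pairs of a clique and a stable set. For perfect graphs no superpolynomial lower bound is known, and to our knowledge $n^{O(\log n)}$ has remained the best upper bound, even without any requirement of efficiency. Hu and Laurent~\cite{HL} obtained bounds that depend on the depth of a decomposition of the graph. The weaker problem of finding a small \emph{clique-stable set separator} has a polynomial solution in several classes~\cite{BLT,CS}, among them perfect graphs with no balanced skew partition~\cite{LT}. For all perfect graphs, we know of no separator smaller than Yannakakis'.

Several of these separators are built from \emph{pure pairs}, that is, pairs of disjoint vertex sets with all edges or no edges between them. If every induced subgraph has a pure pair with both sides of linear size, there is a polynomial separator~\cite{BLT,LT}. Fox~\cite{F} showed that this hypothesis fails already for comparability graphs. Scott, Seymour and Spirkl~\cite{SSS} proved that, for every $c>0$, perfect graphs have pure pairs with sides of size $\varepsilon n$ and $\varepsilon n^{1-c}$, where $\varepsilon>0$ depends on $c$. Recursing on such pairs gives an exponent of order $(c/\varepsilon)\log n$, so this does not by itself improve on Yannakakis' bound.

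\smallskip

\noindent{\bf Our results.} We show that the stable set polytope of a perfect graph has an extended formulation of size $n^{O(\sqrt{\log n})}$, with coefficients in $\{0,\pm1\}$, that can be constructed in time $n^{O(\sqrt{\log n})}$ (Theorem~\ref{thm:main}). We also obtain a deterministic protocol of complexity $O(\log^{3/2}n)$ and a clique-stable set separator of size $n^{O(\sqrt{\log n})}$. The main ingredient is a dichotomy that holds at every scale $p$. Either the graph has a pure pair with one side of size $p$ and the other of linear size, or the players make progress in another way: a few bits discard a constant fraction of the vertices, or a \emph{constant} number of vertex names discard all but $O(p)$ of them. We then show that size and time $n^{o(\log n)}$ can be achieved in every hereditary class other than the class of all graphs (Theorem~\ref{thm:hfree}). By~\cite{P}, the exception is necessary.

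We do not settle Yannakakis' question: our bound is superpolynomial, and we do not know whether it is tight.

\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Graphs.} Let $G$ be a graph with vertex set $V$. We write $N(v)$ for the neighborhood of $v$, and set $N[v]=N(v)\cup\{v\}$ and $N[C]=\bigcup_{v\in C}N[v]$. Two disjoint sets are \emph{complete} (resp.\ \emph{anticomplete}) to each other if all (resp.\ none) of the edges between them are present. In either case they form a \emph{pure pair}. An \emph{odd hole} is an induced cycle of odd length at least five. A graph is \emph{$H$-free} if it has no induced subgraph isomorphic to $H$. Perfect graphs are closed under induced subgraphs and complements, and have no odd holes. Logarithms are in base $2$.

\medskip

\noindent{\bf Stable set polytopes.} Let $\stab(G)$ be the convex hull of the characteristic vectors $\chi^S$ of the stable sets of $G$, and let
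\[
\qstab(G)=\{x\in\R^V_+ : x(K)\le 1 \text{ for every clique } K\},
\]
where $x(K)=\sum_{v\in K}x_v$. An extended formulation for the pair $(\stab(G),\qstab(G))$ is a linear system whose projection onto $\R^V$ contains the first polytope and is contained in the second. If $G$ is perfect, the two polytopes coincide~\cite{Ch}.

\medskip

\noindent{\bf Communication protocols.} In the \emph{clique versus stable set problem}, Alice holds a clique $K$, Bob holds a stable set $S$, and they must decide whether $K\cap S=\emptyset$. A deterministic protocol whose tree has $t$ leaves can be converted into one that exchanges $O(\log t)$ bits~\cite[Lemma~2.8]{KN}. A \emph{clique-stable set separator} is a family of vertex sets such that, whenever $K\cap S=\emptyset$, some member contains $K$ and is disjoint from $S$.

\medskip

\noindent{\bf Regular partitions and sparse subgraphs.} We use the regularity lemma only through the following standard consequence.

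\begin{lem}\label{lem:reg}
For every graph $H$ on $h$ vertices and all $d,\beta,k_0>0$, there are $k_1,n_0$ and a polynomial-time algorithm that, given an $H$-free graph on $n\ge n_0$ vertices, finds:
\begin{itemize}
\item a partition $V_0,V_1,\dots,V_k$ of $V$, with $k_0\le k\le k_1$, $|V_0|\le\beta n$ and $|V_1|=\dots=|V_k|$;
\item a set of at most $\beta k^2$ \emph{exceptional} pairs of indices from $\{1,\dots,k\}$;
\end{itemize}
such that, among any $h$ indices from $\{1,\dots,k\}$, some pair $ij$ is exceptional or has edge density between $V_i$ and $V_j$ outside $[d,1-d]$.
\end{lem}

\begin{proof}
Apply the algorithmic regularity lemma~\cite{ADLRY} with a sufficiently small parameter. By the induced embedding lemma~\cite[Lemma~3.2]{AFKS}, $h$ classes that are pairwise regular, with densities in $[d,1-d]$, contain an induced copy of $H$. Hence the irregular pairs are a valid set of exceptional pairs. Since $k$ is bounded, a valid set can be found by exhaustive search.
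\end{proof}

The next lemma is a case of R\"odl's theorem~\cite{R}. We recall the proof to make clear that it is algorithmic. Throughout the paper, $\theta=10^{-6}$.

\begin{lem}\label{lem:rodl}
There are $\delta\in(0,1)$ and a polynomial-time algorithm that, given a sufficiently large $C_5$-free graph $G$ on $n$ vertices, finds $X\subseteq V$ with $|X|\ge\delta n$ such that, in $G$ or in its complement,
\begin{equation}\label{eq:sparse}
|N[v]\cap X|\le\theta|X|\qquad\text{for all } v\in X.
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:reg} with $H=C_5$, $d=\theta/8$, $\beta$ small and $k_0$ large. By the theorems of Tur\'an and Ramsey, there are $8/\theta$ classes whose pairwise densities are all below $d$ or all above $1-d$. Taking the complement if necessary, assume the former, and let $X'$ be their union. The average of $|N[v]\cap X'|$ over $v\in X'$ is at most $\theta|X'|/4$. Deleting the vertices for which it exceeds $\theta|X'|/2$ leaves at least half of $X'$, and this is the required set.
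\end{proof}

\section{A general approach}\label{sec:general}

Our protocols work in stages. Each stage confines the possible intersection of $K$ and $S$ to a smaller set of vertices, on which the players start again. In this section we formalize this, and explain how a formulation is read off the resulting tree.

A \emph{reduction} for $G$ is a rooted tree in which every inner node is owned by Alice or by Bob. At each inner node, a fixed rule lets the owner select a child as a function of her or his input. A clique (resp.\ stable set) is \emph{consistent} with a node if, on this input, Alice (resp.\ Bob) follows the path from the root to that node at all the nodes of the path that she (resp.\ he) owns. Each leaf $\ell$ is labelled with two sets $U_\ell,W_\ell\subseteq V$ such that
\begin{center}
every clique consistent with $\ell$ is contained in $U_\ell$, and\\
every stable set consistent with $\ell$ is contained in $W_\ell$.
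\end{center}
We call $U_\ell\cap W_\ell$ the \emph{residual set} of $\ell$. A reduction is \emph{final} if all its residual sets have at most one vertex. Our algorithms output the tree, the owners and the labels. The rules are needed only in the analysis.

Exchanging the players, and the two labels, turns a reduction for the complement of $G$ into one for $G$. Reductions can also be composed. At a leaf with labels $U,W$ and residual set $V'$, we may attach a reduction for $G[V']$, played on $K\cap V'$ and $S\cap V'$. A leaf of the latter with labels $U',W'$ is relabelled with $U'\cup(U\setminus V')$ and $W'\cup(W\setminus V')$, so its residual set is still $U'\cap W'$. Finally, every graph on $n$ vertices has a \emph{trivial} final reduction with at most $4^n$ leaves, in which both players send their whole input.

The formulation in the next lemma is obtained by the method of Aprile and Faenza~\cite[Theorem~5]{AF}, who take intersections at Alice's nodes and use Balas' convex hull formulation~\cite{B} at Bob's nodes. We include the short proof for our setting.

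\begin{lem}\label{lem:ef}
Let $G$ be a graph on $n$ vertices. From a final reduction for $G$ with $t$ nodes, one can construct in time $t\cdot n^{O(1)}$ an extended formulation for $(\stab(G),\qstab(G))$ with $O(tn)$ variables, equations and inequalities, and with coefficients in $\{0,\pm1\}$. Moreover, $G$ has a clique-stable set separator of size at most $2t$, and a deterministic protocol of complexity $O(\log t)$ for the clique versus stable set problem.
\end{lem}

\begin{proof}
For each node $s$ take non-negative variables $(x^s,\lambda_s)\in\R^V\times\R$. Require that they equal $(x,1)$ at the root, and that
\begin{align*}
&(x^{s'},\lambda_{s'})=(x^s,\lambda_s) &&\text{for each child $s'$ of a node $s$ of Alice,}\\
&(x^s,\lambda_s)=\textstyle\sum_{s'\text{ child of }s}(x^{s'},\lambda_{s'}) &&\text{for each node $s$ of Bob,}\\
&x^\ell(U_\ell)\le\lambda_\ell,\quad x^\ell_v=0\ \ (v\notin W_\ell) &&\text{for each leaf $\ell$.}
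\end{align*}
Given a stable set $S$, assign $(\chi^S,1)$ to the nodes consistent with $S$, and zero to the others. This is feasible, because at a consistent leaf we have $S\subseteq W_\ell$, and so $|S\cap U_\ell|\le1$. Hence the projection contains $\stab(G)$.

Conversely, take a feasible solution and a clique $K$. We claim that $x^s(K)\le\lambda_s$ at every node $s$ consistent with $K$. At a leaf this follows from $K\subseteq U_\ell$. A consistent node of Alice has a consistent child, and all children of a consistent node of Bob are consistent, so the claim follows by induction. At the root it reads $x(K)\le1$.

The execution on $(K,S)$ ends at a leaf $\ell$ with $K\subseteq U_\ell$ and $S\subseteq W_\ell$. If $K\cap S=\emptyset$, then one of $U_\ell$ and $U_\ell\setminus W_\ell$ contains $K$ and is disjoint from $S$. This gives the separator. Two more bits decide whether the residual vertex, if there is one, belongs to $K\cap S$. The resulting protocol has at most $4t$ leaves, and can be balanced.
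\end{proof}

\section{Perfect graphs}\label{sec:perfect}

We begin with an informal discussion. In Yannakakis' protocol, a player spends $\log n$ bits to name a vertex, and the graph shrinks by half. Suppose instead that there is an anticomplete pair $(P,Q)$, with $Q$ of linear size and $|P|\ge 2^{-g}n$. Every clique misses $P$ or $Q$, and branching on this choice costs, in an amortized sense, $O(g)$ bits per halving. We will show that if there is no pure pair of these sizes, then naming $O(1)$ vertices shrinks the graph by a factor of about $2^g$. This costs $O((\log n)/g)$ bits per halving, and the two costs are equal when $g=\sqrt{\log n}$.

To prove this, we fix a sparse set $X$ of linear size, and classify all vertices by the number of their neighbors in $X$. Passing to a sparse subgraph without large pure pairs, and selecting sets whose neighborhood has a prescribed size, are techniques from the study of pure pairs, see~\cite{SSS}. The use of private neighborhoods to find holes of length five is related to the comb argument of~\cite{CSSS}.

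\smallskip

In the next two lemmas, $G$ is a graph with no odd hole, $X\subseteq V$ is a nonempty set satisfying~\eqref{eq:sparse}, $m=|X|$, and $p$ is an integer with $1\le p\le m/4$. Note that $m\ge1/\theta$. We call a pure pair $(P,Q)$ \emph{large} if $|P|\ge p$ and $|Q|\ge\theta m$. A vertex $v\in V$ is \emph{light} if $|N[v]\cap X|\le m/100$, and \emph{heavy} otherwise. All vertices of $X$ are light.

In both proofs, whenever we use that a pair is not a large pure pair, the pair is given explicitly. The algorithm tests it, and stops if it is one.

\medskip

\noindent{\bf Light vertices.} We first find two sets of linear size such that no light vertex has both a neighbor in the first and many neighbors in the second.

\begin{lem}\label{lem:light}
In polynomial time, one can find either a large pure pair, or sets $A,L\subseteq X$ with $|A|\ge m/4$ and $|L|\ge m/2$ such that every light vertex with a neighbor in $A$ has fewer than $4p$ neighbors in $L$.
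\end{lem}

\begin{proof}
If all components of $G[X]$ have fewer than $m/4$ vertices, we can group them into two anticomplete sets of size at least $m/4$, which form a large pure pair. Otherwise, grow a connected set $C\subseteq X$ in a largest component, one vertex at a time, until $A=N[C]\cap X$ has at least $m/4$ vertices. By~\eqref{eq:sparse}, $|A|\le m/4+\theta m$. The set $B=X\setminus A$ is anticomplete to $C$.

Let $L_0=B$. For $j=1,2,\dots$, look for a light vertex $t_j$ and a neighbor $a_j\in A$ of $t_j$ such that
\[
|N(a_j)\cap L_{j-1}|<2p\le|B_j|,\qquad\text{where } B_j=\bigl(N(t_j)\setminus N(a_j)\bigr)\cap L_{j-1}.
\]
If they exist, set $L_j=L_{j-1}\setminus(N(t_j)\cup N(a_j))$ and continue. Otherwise stop, and set $L=L_{j-1}$. The sets $B_j$ are pairwise disjoint, and
\begin{equation}\label{eq:loss}
|L_{j-1}\setminus L_j|\le2|B_j|\le m/50 .
\end{equation}

When the process stops, every $a\in A$ has fewer than $2p$ neighbors in $L$. This is clear if $a\in C$. If $a\notin C$ had $2p$ neighbors in $L$, we could continue with $t_j=a$ and with a neighbor of $a$ in $C$ as $a_j$. Consequently, if a light vertex $t$ had a neighbor $a\in A$ and at least $4p$ neighbors in $L$, we could continue with $t_j=t$ and $a_j=a$. It only remains to prove that $|L|\ge m/2$.

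We claim that $\sum_{i<j}|B_i|<m/10$ for every step $j$ that is performed. Together with~\eqref{eq:loss}, this gives $|L|\ge 3m/4-\theta m-m/5-m/50\ge m/2$.

Suppose that the claim fails at step $j$. Write
\[
t=t_j,\quad a=a_j,\quad P=B_j,\quad F=N[t]\cup N[a],\quad Y=\textstyle\bigcup_{i<j}B_i .
\]
Then $|Y|\ge m/10$ and $|F\cap X|\le(0.01+\theta)m$. For every $i<j$, the vertices $t_i$ and $a_i$ lie outside $P$ and have no neighbor in $P$. In particular $t\ne t_i$.

Since $|P|\ge p$, fewer than $\theta m$ vertices of $B\setminus P$ have no neighbor in $P$, as otherwise we have a large pure pair. Adding vertices of $P$ one at a time, we therefore find $P_0\subseteq P$ such that $D=N[P_0]\cap B$ satisfies
\[
0.03\,m\le|D|\le(0.03+\theta)m .
\]
Let $Y'$ be the set of vertices of $Y\setminus(F\cup D)$ that have a neighbor in $P$. Then
\[
|Y\setminus Y'|\le(0.04+3\theta)m<|Y|/2 .
\]
Hence there is $i<j$ such that $P'=B_i\cap Y'$ has at least $|B_i|/2\ge p$ vertices. The set
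\[
D'=D\setminus\bigl(F\cup N[t_i]\cup N[a_i]\bigr)
\]
is disjoint from $P'$ and has at least $(0.01-2\theta)m\ge\theta m$ vertices. So, unless $(P',D')$ is a large pure pair, some $v\in D'$ is adjacent to some $y'\in P'$. As $P_0\subseteq F$, we have $v\notin P_0$, so $v$ has a neighbor $y\in P_0$. As $y'\in Y'$, it has a neighbor $z\in P$. Consider the paths
\begin{equation}\label{eq:paths}
t-y-v-y'-t_i\qquad\text{and}\qquad t-z-y'-t_i .
\end{equation}
Neither has a chord, except possibly $tt_i$. Indeed, $v,y'\notin N[t]$ and $y,z,v\notin N[t_i]$, and $y$ is not adjacent to $y'$ because $y'\notin D$.

If $t$ and $t_i$ are adjacent, the first path closes into a hole of length five. So they are not adjacent. The set $C^+=C\cup\{a,a_i\}$ is connected and contains a neighbor of each of $t$ and $t_i$. Hence there is an induced path from $t$ to $t_i$, of length at least two, with interior in $C^+$. The vertices $y,v,y',z$ lie in $B$, and by their choice none of them is adjacent to $a$ or $a_i$. They are therefore anticomplete to $C^+$, and the new path forms a hole with each of the two paths in~\eqref{eq:paths}. These two holes have length at least five, and their lengths differ by one. One of them is odd, a contradiction.
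\end{proof}

\noindent{\bf Heavy vertices.} Here the players will use vertices of their own inputs: first a vertex $t$ of Bob, then an extremal vertex $b$ of Alice. For $t\in V$, let
\[
X_t=N(t)\cap X,\qquad \Gamma(t)=\{c\in V\setminus N[t] : |N(c)\cap X_t|\ge6\theta m\},
\]
and for $b\in\Gamma(t)$ let
\[
M(t,b)=\{c\in\Gamma(t)\cap N[b] : |N(c)\cap X_t|\ge|N(b)\cap X_t|\}.
\]
The reason for this definition is that, if $K$ is a clique and $b$ minimizes $|N(b)\cap X_t|$ over $K\cap\Gamma(t)$, then $K\cap\Gamma(t)\subseteq M(t,b)$.

\begin{lem}\label{lem:heavy}
If $|M(t,b)|\ge2p$, then one can find a large pure pair in polynomial time.
\end{lem}

\begin{proof}
We will repeatedly use the following fact.
\begin{itemize}
\item[$(*)$] Let $c,c'\notin N[t]$ be adjacent. If $z\in X_t$ is adjacent to $c$ but not to $c'$, and $z'\in X_t$ is adjacent to $c'$ but not to $c$, then $z$ and $z'$ are adjacent.
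\end{itemize}
Indeed, otherwise $t,z,c,c',z'$ is a hole of length five.

Let $M=M(t,b)$ and $Z=N(b)\cap X_t$. Then $|Z|\ge6\theta m$, and $M$ is disjoint from $X_t$. For $c\in M$ let $E_c=Z\setminus N(c)$. If $E_c\neq\emptyset$, then $c$ is adjacent to $b$. Moreover, as $|N(c)\cap X_t|\ge|Z|$, the vertex $c$ has a neighbor $a_c\in X_t\setminus Z$. Applying $(*)$ to $b$ and $c$ gives $E_c\subseteq N(a_c)$. By~\eqref{eq:sparse}, it follows that $|E_c|\le\theta m$ for all $c\in M$.

By double counting, at most $2\theta m$ vertices of $Z$ belong to $E_c$ for at least half of the $c\in M$. The vertices of $Z$ that belong to no $E_c$ are complete to $M$, so we may assume that there are fewer than $\theta m$ of them. Hence there are $c\in M$ and $a'\in E_c$ such that $M'=M\cap N(a')$ has at least $|M|/2\ge p$ vertices. Let $a=a_c$, and note that $a$ and $a'$ are adjacent. We claim that
\begin{equation}\label{eq:trapped}
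E_{c'}\subseteq N(a)\cup N(a')\qquad\text{for all }c'\in M'.
\end{equation}
Fix $c'\in M'$. Then $c'\ne c$, and there are three cases.
\begin{enumerate}
\item \emph{$c'$ is adjacent to $a$.} Since $a$ is not adjacent to $b$, we have $c'\neq b$. Applying $(*)$ to $b$ and $c'$ gives $E_{c'}\subseteq N(a)$.
\item \emph{$c'$ is adjacent to $c$.} Since $a'$ is adjacent to $c'$ but not to $c$, applying $(*)$ to $c$ and $c'$ gives $E_{c'}\setminus E_c\subseteq N(a')$. We already know that $E_c\subseteq N(a)$.
\item \emph{$c'$ is adjacent to neither.} As $|Z|>4\theta m$, there is a vertex $v\in Z$ outside $E_c\cup E_{c'}\cup N[a]\cup N[a']$. Then $v,c,a,a',c'$ is a hole of length five, so this case does not occur.
\end{enumerate}
By~\eqref{eq:trapped}, $M'$ is complete to $Z\setminus(N(a)\cup N(a'))$, which has at least $4\theta m$ vertices. This is a large pure pair.
\end{proof}

\noindent{\bf The protocol.} We now combine the two lemmas into one stage. Let $\delta$ be the constant of Lemma~\ref{lem:rodl}.

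\begin{lem}\label{lem:stage}
There is a polynomial-time algorithm that, given a sufficiently large perfect graph $G$ on $n$ vertices and an integer $1\le p\le\delta n/4$, outputs a reduction for $G$ of height at most three and of one of the following types.
\begin{enumerate}
\item[(i)] It has two leaves, whose residual sets have at most $n-p$ and $(1-\theta\delta)n$ vertices, respectively.
\item[(ii)] It has two leaves whose residual sets have at most $(1-\delta/4)n$ vertices, and at most $(n+1)^{802}$ other leaves, whose residual sets have at most $1300\,p/\delta$ vertices.
\end{enumerate}
\end{lem}

\begin{proof}
Find $X$ by Lemma~\ref{lem:rodl}. As the statement is invariant under taking complements, we may assume that~\eqref{eq:sparse} holds in $G$. We have $m=|X|\ge\delta n$ and $p\le m/4$. Apply Lemma~\ref{lem:light}, and apply Lemma~\ref{lem:heavy} to every pair $(t,b)$ with $|M(t,b)|\ge2p$.

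Suppose that a large pure pair $(P,Q)$ is found. If it is anticomplete, Alice announces which of $V\setminus P$ and $V\setminus Q$ contains her clique. If it is complete, Bob does the same for his stable set. This is a reduction of type (i).

Otherwise, we have sets $A,L$ as in Lemma~\ref{lem:light}, and $|M(t,b)|<2p$ for all $t\in V$ and $b\in\Gamma(t)$. Let $T$ be the set of light vertices with a neighbor in $A$. There are fewer than $4pn$ adjacent pairs in $T\times L$. Hence the set $L'$ of vertices of $L$ with fewer than $16pn/m$ neighbors in $T$ has at least $m/4$ elements. The players send three messages.

\begin{enumerate}
\item If $K$ misses $A$ or $L'$, Alice names a set that it misses and the reduction ends, with $U$ the complement of that set and $W=V$. This accounts for the first two leaves in (ii). Otherwise she sends vertices $u\in K\cap A$ and $u'\in K\cap L'$.

\item Bob sends a sequence $t_1,\dots,t_r$ of vertices of $S$, which he builds as follows. As long as some vertex of $S$ has at least $m/400$ neighbors in $X$ that are adjacent to no vertex chosen so far, he appends such a vertex. Clearly $r\le400$, and $S$ is contained in
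\[
W=\Bigl\{c\in V\setminus\textstyle\bigcup_iN(t_i) : \bigl|\bigl(N(c)\cap X\bigr)\setminus\bigcup_iN(t_i)\bigr|<m/400\Bigr\}.
\]

\item For each $i\le r$, Alice either reports that $K\cap\Gamma(t_i)=\emptyset$, in which case we set $M_i=\emptyset$, or sends a vertex $b_i\in K\cap\Gamma(t_i)$ minimizing $|N(b_i)\cap X_{t_i}|$, in which case we set $M_i=M(t_i,b_i)$. Then $K$ is contained in
\[
U=\bigl(N[u]\cap N[u']\bigr)\setminus\textstyle\bigcup_i\bigl(\Gamma(t_i)\setminus M_i\bigr).
\]
\end{enumerate}

We create a leaf, with the labels $U,W$ above, for each choice of $u\in A$, of $u'\in L'$, of a sequence of at most $400$ vertices $t_i$, and of the vertices $b_i\in\Gamma(t_i)$ or the corresponding reports. There are at most $(n+1)^{802}$ such leaves, and they can be listed in polynomial time. It remains to bound $|U\cap W|$.

A light vertex of $U$ other than $u$ and $u'$ is adjacent to both of them, so it lies in $T\cap N(u')$. Hence $U$ has at most $2+16p/\delta$ light vertices.

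Now let $c\in U\cap W$ be heavy and different from $t_1,\dots,t_r$. It has more than $m/100-1\ge m/200$ neighbors in $X$. Since $c\in W$, more than $m/400$ of them lie in $\bigcup_iX_{t_i}$, and so more than $m/400^2\ge6\theta m$ lie in a single $X_{t_i}$. Also $c\notin N[t_i]$, so $c\in\Gamma(t_i)$. As $c\in U$, we conclude that $c\in M_i$. Hence $U\cap W$ has at most $400+400\cdot2p$ heavy vertices, and at most $1300\,p/\delta$ vertices in total.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{thm:main}
There is an algorithm that, given a perfect graph $G$ on $n$ vertices, outputs an extended formulation of $\stab(G)$ of size $n^{O(\sqrt{\log n})}$, with coefficients in $\{0,\pm1\}$, in time $n^{O(\sqrt{\log n})}$. Moreover, $G$ has a clique-stable set separator of size $n^{O(\sqrt{\log n})}$, and its clique versus stable set problem has deterministic communication complexity $O(\log^{3/2}n)$.
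\end{thm}

\begin{proof}
Set $g=\sqrt{\log n}$ and $p=\lceil2^{-g}n\rceil$. Choose a constant $n_1\ge2$ such that, for $n\ge n_1$, Lemma~\ref{lem:stage} applies with this $p$ and $1300\,p/\delta\le2^{-g/2}n$. We build a final reduction recursively. If $n<n_1$, we use the trivial one. Otherwise we apply Lemma~\ref{lem:stage}, and recurse on the subgraph induced by each residual set.

Let $\kappa=1/(\theta\delta)$ and $\varphi(n)=n^{\kappa\sqrt{\log n}}$. We show by induction that, for $n\ge1$, the number of leaves is at most $4^{n_1}\varphi(n)$. This is clear for $n<n_1$, so let $n\ge n_1$ and $\alpha=\kappa g$. For a leaf $\ell$ of the first stage, let $n_\ell=\max\{1,|U_\ell\cap W_\ell|\}$. Then $n_\ell<n$ and
\[
\varphi(n_\ell)\le n_\ell^{\alpha}=(n_\ell/n)^\alpha\varphi(n),
\]
so it is enough to check that $\sum_\ell(n_\ell/n)^\alpha\le1$. For a stage of type (i), this sum is at most
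\[
(1-2^{-g})^\alpha+(1-\theta\delta)^\alpha\le1-2^{-g}+2^{-\theta\delta\alpha}=1 .
\]
For a stage of type (ii), using $\kappa\ge10^6$, it is at most
\[
2(1-\delta/4)^\alpha+(n+1)^{802}\,2^{-g\alpha/2}\le2^{1-g/(4\theta)}+n^{1604-\kappa/2}\le1 .
\]

The residual set shrinks at every stage, so the tree has height $O(n)$ and $O(n\,\varphi(n))$ nodes. Each stage is computed in polynomial time, so the whole reduction is computed in time $n^{O(1)}\varphi(n)$. The statement follows from Lemma~\ref{lem:ef} and the equality $\stab(G)=\qstab(G)$.
\end{proof}

Two remarks are in order. First, the construction of the reduction uses only that neither $G$ nor its complement has an odd hole, and no decomposition theorem for perfect graphs is needed. Second, the constant $\kappa$ is enormous, since $\delta$ comes from the regularity lemma, so the improvement is purely asymptotic.

\section{Graphs with a forbidden induced subgraph}\label{sec:hfree}

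The proof of Theorem~\ref{thm:main} relies on the absence of all odd holes. In this section we show that a single forbidden induced subgraph already allows an improvement on $n^{O(\log n)}$, although a much smaller one. The players look for classes of a regular partition that both of their inputs meet, and send one vertex each from a bounded number of them.

\begin{thm}\label{thm:hfree}
For every graph $H$ and every $\varepsilon>0$, there is an algorithm that, given an $H$-free graph $G$ on $n$ vertices, outputs an extended formulation for $(\stab(G),\qstab(G))$ of size $O(n^{\varepsilon\log n})$ in time $O(n^{\varepsilon\log n})$.
\end{thm}

\begin{proof}
Let $h=|V(H)|$. Choose $d>0$ so small that $\xi=4h\sqrt d$ satisfies $\xi<1$ and $2h/\log(1/\xi)<\varepsilon$. For $n\ge n_0$, apply Lemma~\ref{lem:reg} with $\beta=d^2/2$ and $k_0=1/d$. Call a pair of indices \emph{low}, \emph{high} or \emph{mixed} according to whether its density is below $d$, above $1-d$, or in $[d,1-d]$. Call an index \emph{good} if it belongs to at most $dk$ exceptional pairs. At most $dk$ indices are not good.

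A vertex $v\in V_i$ is \emph{typical} if $i$ is good, $v$ has at most $\sqrt d\,n$ neighbors in the classes $V_j$ with $ij$ low, and $v$ has at most $\sqrt d\,n$ non-neighbors in the classes $V_j$ with $ij$ high. By Markov's inequality, at most a $2\sqrt d$ fraction of a class with good index is not typical. Hence at most $(\beta+d+2\sqrt d)n\le4\sqrt d\,n$ vertices of $G$ are not typical.

Alice announces the set $I_A$ of indices $i$ such that $K$ contains a typical vertex of $V_i$, and Bob announces the corresponding set $I_B$ for $S$. Let $J$ be the maximal subset of $I_A\cap I_B$, chosen greedily, in which all pairs are mixed and not exceptional. By Lemma~\ref{lem:reg}, $|J|<h$. For every $j\in J$, Alice sends a typical vertex $u_j\in K\cap V_j$, and Bob sends a typical vertex $w_j\in S\cap V_j$. Let $U$ be obtained from $V$ by deleting the vertices outside $\bigcap_{j\in J}N[u_j]$, and the typical vertices of the classes $V_i$ with $i\notin I_A$. Let $W$ be obtained from $V$ by deleting $\bigcup_{j\in J}N(w_j)$, and the typical vertices of the classes $V_i$ with $i\notin I_B$. Then $K\subseteq U$ and $S\subseteq W$.

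A typical vertex $v\in U\cap W$ lies in some $V_i$ with $i\in I_A\cap I_B$. By the maximality of $J$, there is $j\in J$ such that $i=j$, or $ij$ is exceptional, low or high. For a fixed $j$, each of the first two cases accounts for at most $dn$ vertices. Each of the last two accounts for at most $\sqrt d\,n$, since there $v$ is adjacent to $u_j$ and not to $w_j$. Therefore
\[
|U\cap W|\le4\sqrt d\,n+(h-1)(2d+2\sqrt d)n\le\xi n .
\]

This stage has at most $4^{k_1}n^{2h}$ leaves, and can be computed in polynomial time. We recurse, using the trivial reduction on graphs with fewer than $n_0$ vertices. Along any path there are at most $1+\log n/\log(1/\xi)$ nontrivial stages, so the final reduction has $n^{2h\log n/\log(1/\xi)+O(1)}$ nodes. We conclude by Lemma~\ref{lem:ef}.
\end{proof}

The hypothesis of Theorem~\ref{thm:hfree} cannot be dropped. By Yannakakis' factorization argument~\cite{Y}, an extended formulation for $(\stab(G),\qstab(G))$ of size $t$ yields a cover of the disjoint pairs $(K,S)$ by at most $t+1$ rectangles that contain no intersecting pair. By~\cite[Corollary~1.1]{P}, there is an infinite family of graphs for which such covers have size $n^{\Omega(\log n)}$. Hence a hereditary class of graphs admits extended formulations for $(\stab(G),\qstab(G))$ of size $n^{o(\log n)}$ if and only if it is not the class of all graphs.

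\end{document}
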